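\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Orb}{\mathcal{O}}

\begin{document}

\title[Number of Connected Essential Surfaces]{The Number of Closed Connected Essential Surfaces in an Atoroidal 3-Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a compact, orientable, irreducible, $\partial$-irreducible, atoroidal 3-manifold, for instance any orientable hyperbolic 3-manifold of finite volume, we count the isotopy classes of closed, connected, orientable essential surfaces of genus at most $g$. We show that if there is such a surface, then the count is $g^{s+o(1)}$ for a real number $s$, and the error in its logarithm is $O((\log\log g)^2)$. So the power law conjectured by Dunfield, Garoufalidis, and Rubinstein holds in every such manifold, up to a subpolynomial factor and with a real exponent. The result follows from a counting theorem for arbitrary families of interval isometries with a prescribed number of orbits.
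\end{abstract}

\maketitle
\tableofcontents

\section{Motivation}

Cutting along essential surfaces is one of the oldest ways to understand a 3-manifold $M$, and one would like to know how many such surfaces $M$ contains. Let $a_M(g)$ be the number of isotopy classes of closed, connected, orientable essential surfaces of genus $g$. Jaco and Oertel \cite{JO} showed that it is finite when $M$ is irreducible and atoroidal. Dunfield, Garoufalidis, and Rubinstein \cite{DGR} proved, for a large class of manifolds, that the count of \emph{possibly disconnected} essential surfaces by Euler characteristic is eventually quasi-polynomial. Their method identifies surfaces with lattice points in cones, and it does not detect which lattice points are connected.

On the basis of extensive computations, they conjectured that
\[
\bar a_M(g)=\sum_{h\le g}a_M(h)
\]
is either bounded or asymptotic to $cg^s$ with $s$ an integer. This would be a 3-dimensional analogue of Mirzakhani's count of simple closed curves \cite{Mir}. They also identified the missing tool: a general theory of the number of orbits of a family of interval isometries. Our main theorem shows that the connected count always has a growth exponent.

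\begin{Th}\label{main}
Let $M$ be a compact, orientable, irreducible, $\partial$-irreducible, atoroidal 3-manifold that contains a closed orientable essential surface. Then there are real numbers $s\ge0$ and $C$ such that, for all large $g$,
\[
g^{s}(\log g)^{-C}\ \le\ \bar a_M(g)\ \le\ g^{s}(\log g)^{C\log\log g}.
\]
In particular, $\log\bar a_M(g)/\log g$ converges.
\end{Th}

The manifold may be closed and may contain nonorientable essential surfaces. We deduce the theorem from the following result on interval isometries, whose terms are defined in Section~\ref{Background}.

\begin{Th}\label{orbits}
Let $E$ be a system and let $\Omega$ be a finite set with an involution. Let $N(T)$ be the number of weights $x$ of $E$ with $|x|\le T$ whose set of orbits is isomorphic to $\Omega$. Unless $N$ is identically zero, there are $s\ge0$ and $C$ such that, for all large $T$,
\[
T^{s}(\log T)^{-C}\ \le\ N(T)\ \le\ T^{s}(\log T)^{C\log\log T}.
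\]
\end{Th}

Earlier work on $a_M$ gives either exact answers for particular manifolds or upper bounds. The count vanishes for 2-bridge knots \cite{HT}. Lee \cite{Lee21,Lee26} expressed it through the Euler totient function for two census manifolds. Basilio \cite{Bas} found $a_M(g)=8\phi(g-1)$ for $g\ge3$ for Montesinos knots with four tangles whose denominators are at least $3$, so that $s=2$ for these knots. Hass, Thompson, and Tsvietkova \cite{HTT} and Lackenby and Tsvietkova \cite{LT} bound the number of surfaces of a fixed genus in terms of crossing number and volume. Ellefsen \cite{Ell} identified the exponent of the disconnected count with the dimension of a space of measured laminations. For immersed surfaces the growth is instead of order $g^{2g}$, by Kahn and Markovic \cite{KM}.

We do not prove that $s$ is an integer, or that $\bar a_M(g)/g^s$ converges. Integrality fails in the generality of Theorem~\ref{orbits}. That theorem applies to normal curves on a triangulated surface, and Magee \cite{Mag} showed that the one-sided simple closed curves on a thrice-punctured projective plane grow with a non-integer exponent.

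Sections~\ref{Background} and~\ref{Convention} contain background and conventions, and Section~\ref{Idea} outlines the argument. Section~\ref{Tools} cuts a system of intervals down to a given scale, and Section~\ref{Periods} describes the pieces that remain long. Section~\ref{Exchange} combines the large-scale part of one weight with the small-scale part of another. Section~\ref{Distinct} shows that different choices rarely give the same result. The two theorems are proved in Section~\ref{Counts}.

\section{Background}\label{Background}

A closed orientable surface in $M$ is \emph{essential} if it is incompressible and no component is a sphere or is parallel to the boundary. We use the following theorem of Oertel.

\begin{Th}[Oertel \cite{Oer88}, Theorem 4.1]\label{Oertel}
Let $M$ be compact, orientable, irreducible and $\partial$-irreducible. There are finitely many branched surfaces $B_i$ in $M$ such that:
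\begin{enumerate}
\item every orientable essential surface is isotopic to a surface carried with positive weights by some $B_i$;
\item every orientable surface carried by some $B_i$ is essential;
\item orientable surfaces carried by $B_i$ with different positive weights are not isotopic.
\end{enumerate}
\end{Th}

The $B_i$ are transversely recurrent incompressible branched surfaces without isotopy relations. For (2), see also \cite[Theorem 2]{Oer84}. A summary is given in \cite[Section 2.1]{Ell}.

The next definition describes the interval pairings of Agol, Hass, and Thurston \cite{AHT} with the order of their endpoints fixed. Every interval is listed with both orientations, so that all the pairings are translations.

\begin{Def}
A \emph{system} $E$ is a finite set of \emph{letters} with an involution $a\mapsto\bar a$, which may fix letters, together with a finite set of \emph{relations} $a=b_1\cdots b_k$, where $k\ge1$. This set contains $\bar a=\bar b_k\cdots\bar b_1$ whenever it contains $a=b_1\cdots b_k$. A \emph{solution} is a real vector $x$ with $x_a=x_{\bar a}$ for each letter and $x_a=x_{b_1}+\dots+x_{b_k}$ for each relation. A \emph{weight} is a solution with positive integer entries, and $|x|=\sum_a x_a$.

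For a weight $x$, let $I(x)$ be the disjoint union of the intervals $I_a=[0,x_a]$. Each relation gives $k$ \emph{bands}, the $i$th of which translates $I_{b_i}$ into $I_a$ by the \emph{offset} $x_{b_1}+\dots+x_{b_{i-1}}$. The \emph{mirror} takes $t\in I_a$ to $x_a-t\in I_{\bar a}$. A \emph{unit} is a subinterval $[j,j+1]$ with $j\in\Z$. The bands generate an equivalence relation on units, whose classes are the \emph{orbits}. We write $\Orb(x)$ for the set of orbits, with the involution induced by the mirror. An interval has \emph{period} $p$ if any two of its units at distance $p$ lie in the same orbit.
\end{Def}

\begin{Lemma}\label{BranchedSystem}
For each closed branched surface $B$ there is a system whose weights $x$ correspond linearly and bijectively to the positive integer weights on $B$. The carried surface is connected and two-sided if and only if $\Orb(x)$ consists of two orbits interchanged by the mirror.
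\end{Lemma}
\begin{proof}
Triangulate $B$ so that the branch locus lies in the 1-skeleton. The letters are the cooriented edges and triangles, and the involution reverses the coorientation. Along an edge $a$, the adjacent triangles lie on two sides, and on each side they are stacked in a linear order. These two stacks give two relations for $a$. The units are the cooriented cells of the carried surface. Hence the orbits are the components of its coorientation double cover.
\end{proof}

We state three further results that will be needed.

\begin{Th}[Fine--Wilf \cite{FW}]\label{FineWilf}
A word of length at least $p+q$ that has periods $p$ and $q$ has period $\gcd(p,q)$.
\end{Th}

\begin{Th}[de Bruijn--Erd\H os \cite{dBE}]\label{dBE}
If $f\ge0$ and $f(u+v)\le f(u)+f(v)+C\log(u+v)$ for all positive integers $u,v$, then $f(n)/n$ has a finite limit.
\end{Th}

\begin{Lemma}\label{Sieve}
For each $m$ there is a constant $C$ with the following property. Let $D\ge3$ be an integer, and for each prime $q>2m$ dividing $D$ forbid at most $m$ residue classes modulo $q$. Then every interval of length $(2\log D)^C$ contains an integer that is not forbidden.
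\end{Lemma}
\begin{proof}
For bounded $D$, use the Chinese remainder theorem. For large $D$, let $y=(\log D)^2$ and take an interval of length $Y=y^{C}$. By the fundamental lemma of the sieve \cite[Theorem 2.5]{HR}, at least $cY/(\log y)^m$ of its integers survive the primes up to $y$, provided $C$ is large in terms of $m$. At most $\log_2D$ larger primes divide $D$, and each removes at most $2mY/y$ integers. Together they remove $O(Y/\log D)$, which is fewer than the number of survivors.
\end{proof}

\section{Convention}\label{Convention}

We fix $E$ and $\Omega$, and let $X$ be the set of weights with $\Orb(x)\cong\Omega$. We assume that $X$ is nonempty. Intervals have integer endpoints, and $r$ denotes a positive integer. Constants may depend on $E$ and $\Omega$.

A \emph{form} is an integer linear form on the solutions of a system. If $H$ is a group of forms and $y$ is an integer solution, then $\gcd H(y)$ is the greatest common divisor of the numbers $h(y)$ with $h\in H$.

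In Section~\ref{Periods} we study a sequence of pairs $(x,r)$, with $x\in X$, along a fixed non-principal ultrafilter. We suppress the index, and statements are meant for almost all terms. Combinatorial data of bounded size are then constant. For positive quantities, we write $A\lesssim B$ if $A/B$ is bounded, $A\prec B$ if $A/B\to0$, and $A\approx B$ if $A\lesssim B\lesssim A$. Exactly one of $A\prec B$, $A\approx B$ and $A\succ B$ holds.

\section{Idea of the Proof}\label{Idea}

Given $x\in X$ and a scale $r$, we cut $I(x)$ along the orbits of the endpoints of the bands. This writes $x=\Phi z$, where $z$ is a weight of a system of bounded size and $\Phi$ is a linear map that preserves orbits. If every entry of $z$ were $O(r)$, we could regard $\Phi$ as the part of $x$ above the scale $r$ and $z$ as the part below it. We could then exchange $z$ for a weight coming from a different $x$.

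Some letters may remain much longer than $r$, because cutting them further would destroy the bound on the size of the system. The main step is to show that these letters have a period $O(r)$, and that this periodicity follows from boundedly many inequalities on greatest common divisors. Their lengths can then be varied almost freely, since a sieve restores the inequalities at a polylogarithmic cost.

In this way each weight splits into a \emph{head} and a \emph{tail}, and there are finitely many \emph{types}. Any head can be joined to any tail of the same type. It follows that $\log N(2^n)$ is nearly subadditive, which gives the exponent and the lower bound. It also follows that $\log N(2^n)$ is nearly convex, which gives the upper bound.

Cutting along singular orbits and treating periodic pieces separately are ideas from Makanin's algorithm \cite{Mak} and the Rips machine \cite{BF,GLP}. The use of Theorem~\ref{FineWilf} to merge periods is the periodic merger of \cite{AHT}. What counting requires in addition is a procedure that stops at any prescribed scale, has finitely many outcomes, and can be reversed.

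\section{Tools and Definitions Used for Counting Orbits}\label{Tools}

Fix $x\in X$. A \emph{pairing} is a band or the inverse of a band. The endpoints of the intervals $I_a$ and of the domains of the pairings are the \emph{singular points}. A \emph{step} applies a pairing to a point or an interval contained in its domain, and a \emph{chain} is a sequence of steps. Two intervals joined by a chain are \emph{copies} of each other.

\begin{Def}
A \emph{cut set} is a mirror-invariant set $S$ of integer points of $I(x)$ that contains the singular points, and in which every point is joined to a singular point by a chain inside $S$. An \emph{$S$-interval} is an interval with endpoints in $S$, and an \emph{item} is a minimal $S$-interval.

A point of $S$ in the domain of a pairing $\varphi$ is \emph{matched} for $\varphi$ if its image lies in $S$. The \emph{complexity} of $S$ is the number of unmatched points, counted once for each pairing. An interval between consecutive matched points is a \emph{free item} of $\varphi$ if it and its image are both items. Otherwise it is a \emph{zone} of $\varphi$. The set $S\cup\varphi^{-1}(S)$ divides each zone into \emph{overlaps}, and we identify each overlap with its image.
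\end{Def}

\begin{Def}
The system $E_S$ has two kinds of letters. The first are the items, where each free item of a pairing is identified with its image. The second are the overlaps. For each item in a zone there is a relation expressing it as the product of its overlaps. The involution comes from the mirror. The lengths of the letters form a weight $z$ of $E_S$.
\end{Def}

\begin{Lemma}\label{Deform}
The size of $E_S$ is bounded in terms of the complexity of $S$. For every weight $y$ of $E_S$, giving each item the length of its letter produces a weight $\Phi y$ of $E$. The map $\Phi$ is linear, $\Phi z=x$, and $\Orb(\Phi y)\cong\Orb(y)$. The points corresponding to $S$ form a cut set in $I(\Phi y)$ with the same matched points and the same system.
\end{Lemma}
\begin{proof}
Each zone or its image contains an unmatched point. So the numbers of zones, of items in zones, and of overlaps are bounded. Take any item, and follow a chain in $S$ from its left endpoint to a singular point. The item is carried along as a free item until it lies in a zone or is adjacent to a singular point. This bounds the number of letters.

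For any weight $y$, a free item and its image receive the same length, and so do a zone and its image. Hence $\Phi y$ is a weight and matched points stay matched. The overlaps have positive length, so unmatched points stay unmatched and keep their order. The identifications made by the bands of $E$ are those made along free items together with those made along overlaps. This gives the isomorphism of orbit sets.
\end{proof}

We call $I(\Phi y)$ a \emph{deformation}. Each $S$-interval has a counterpart in every deformation.

\begin{Def}
Let $c$ be unmatched for $\varphi$. Subdivide the item containing $\varphi(c)$ at that point. Subdivide in the same way every item with the same letter, and the mirror images of these items. The resulting cut set is an \emph{elementary refinement} of $S$.
\end{Def}

After an elementary refinement, the new zones lie in the old ones and the complexity is bounded in terms of the old complexity. Every deformation for the new cut set is a deformation for the old one. The lengths of the new letters are forms in the lengths of the old letters, and conversely.

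We now construct the cut set attached to the scale $r$.

\begin{Def}
A \emph{side} $e$ is a singular point $\sigma$ together with a direction. Let $W_e(w)$ be the interval of length $w$ that starts at $\sigma$ and extends in that direction. Let $K_e(w)$ be the set of images of $\sigma$ under chains that carry $W_e(w)$. If $W_e(w)$ does not fit in $I(x)$, put $K_e(w)=\{\sigma\}$.

Let $w_e$ be the least integer $w\ge r$ such that distinct points of $K_e(w)$ in the same interval $I_a$ are at distance at least $w/1000$. Put $K_e=K_e(w_e)$ and $S_0=S_0(x,r)=\bigcup_eK_e$.

A \emph{gate} of $K_e$ is a point of $K_e$ together with a pairing defined at that point. It is \emph{open} if the copy of $W_e(w_e)$ at the point lies in the domain of the pairing, and \emph{closed} otherwise.
\end{Def}

The set $K_e$ consists of the points reached from $\sigma$ through open gates. A closed gate lies within $w_e$ of an end of a domain, so $K_e$ has boundedly many closed gates. Therefore $S_0$ is a cut set of bounded complexity. An interval of length $\ell$ contains $O(1+\ell/r)$ points of $S_0$.

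We say that $[u,v]$ has \emph{strong period} $\tau>0$ if $[u,v-\tau]$ and $[u+\tau,v]$ are copies.

\begin{Lemma}\label{Strong}
Let $J$ be an interval of length greater than $|\Omega|$ with no point of $S_0$ in its interior. Then $J$ is a union of two intervals $J_1,J_2$, and each $J_i$ either has length less than $r$ or has a strong period at most $|J_i|/1000$.
\end{Lemma}
\begin{proof}
We first show that some copy of $J$ has a singular point in its interior. Suppose not. Then any domain that meets the interior of a copy of $J$ contains that copy. So the orbit of a unit of $J$ consists of the corresponding units in the copies of $J$. Two units of $J$ lie in the same orbit, and hence some chain carries $J$ to $J+\tau$ with $0<|\tau|<|J|$. The copies $J$ and $J+\tau$ share a unit, so the same chain carries $J+\tau$ to $J+2\tau$. Repeating this gives infinitely many copies, which is impossible.

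Thus some copy of $J$ is $W_{e_1}(\ell_1)\cup W_{e_2}(\ell_2)$, where $e_1,e_2$ are the two sides of one singular point and $\ell_1,\ell_2>0$. Let $J_1,J_2$ be the corresponding parts of $J$. If $\ell_i\ge w_{e_i}$, then the common endpoint of $J_1$ and $J_2$ lies in $K_{e_i}$, contrary to the hypothesis. So $\ell_i<w_{e_i}$. If also $\ell_i\ge r$, then by the minimality of $w_{e_i}$ there are two copies $W$ and $W+\tau$ of $J_i$ with $0<\tau<\ell_i/1000$. Hence $W$ has strong period $\tau$, and so does its copy $J_i$.
\end{proof}

\section{Description of Large Letters in Terms of Periods}\label{Periods}

Throughout this section we follow a sequence $(x,r)$ as in Section~\ref{Convention}. A \emph{refinement} is a bounded number of elementary refinements. We start from $S_0$, and write $S$ for the current cut set and $z$ for the weight of $E_S$. Forms have fixed coefficients along the sequence.

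\begin{Def}
Consider the letters of $E_S$ of length $\succ\mu$, for some $\mu\ge1$. They are the vertices of a graph that has an edge for each band between two of them, labelled by its offset. The components of this graph are the \emph{classes}. The \emph{holonomy} of a closed walk is the signed sum of its labels. For a class $c$, let $H_c$ be the group of forms consisting of the holonomies in $c$. When $\mu=r$, we call these letters \emph{large}.
\end{Def}

\begin{Def}
A \emph{condition} is a pair $(H,L)$, where $H$ is a group of forms and $L$ is a form. A weight $y$ \emph{satisfies} it if $0<2\gcd H(y)\le L(y)$. It is \emph{safe} if $0<4\gcd H(z)\le L(z)$ and $L(z)\succ r$.
\end{Def}

\begin{Prop}\label{Structure}
There are a refinement $S$ of $S_0$ and finitely many safe conditions such that the following hold for each class $c$ of large letters.
\begin{enumerate}
\item $0<\gcd H_c(z)\lesssim r$.
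\item For every weight $y$ of $E_S$ that satisfies the conditions, each letter of $c$ has period $\gcd H_c(y)$.
\end{enumerate}
\end{Prop}

We need four lemmas. The first one gives (1).

\begin{Lemma}\label{SmallGcd}
If $c$ is a class of letters of length $\succ\mu$, then $0<\gcd H_c(z)\lesssim\mu$.
\end{Lemma}
\begin{proof}
Let $p=\gcd H_c(z)$. Label the units of the letters of $c$ by $\Z/p\Z$, so that consecutive units have consecutive labels and the bands between letters of $c$ preserve labels. Every other band that meets these letters comes from a letter of length $\lesssim\mu$. So the number of labels met by such bands is $\lesssim\mu$. The units with any other label form a union of orbits, and there are only $|\Omega|$ orbits. Thus the total number of labels that occur is $\lesssim\mu$. A letter of $c$ has length $\succ\mu$, so $0<p\lesssim\mu$.
\end{proof}

\begin{Def}
Let $J$ be a letter of $E_S$, or an $S$-interval made of boundedly many items. It is \emph{certified} by a group of forms $H$ if there are finitely many safe conditions such that $J$ has period $\gcd H(y)$ in every deformation $y$ that satisfies them. We require $\gcd H(z)>0$, and call this number the \emph{certified period}.
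\end{Def}

Certification survives refinement and passes to subintervals.

\begin{Lemma}\label{Glue}
Let finitely many certified intervals, with certified periods at most $p$, be the vertices of a finite connected graph. Suppose that each edge identifies a subinterval of one vertex with a subinterval of another, by a translation that preserves orbits in every deformation. Suppose that the offset and the length $L$ of each edge are forms, with $L(z)\ge4p$ and $L(z)\succ r$.

Then all the vertices are certified by one group, which contains the given groups and the holonomy of every closed walk.
\end{Lemma}
\begin{proof}
Add the safe conditions $(H,L)$ for each given group $H$ and each edge length $L$. In a deformation that satisfies them, every edge is at least as long as the sum of any two of the periods. By Theorem~\ref{FineWilf}, an edge has as a period the greatest common divisor of the periods of its two vertices. It contains a full period of each vertex, so both vertices have this period too. Repeating the argument, all the vertices have period $p'$, the greatest common divisor of the given periods.

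The orbit of a unit in a vertex now depends only on its position in $\Z/p'\Z$, and each edge identifies two entire copies of $\Z/p'\Z$. So the holonomy of each closed walk is also a period.
\end{proof}

A step on an interval is \emph{free} if the interior of the interval meets no zone of the pairing. A chain is \emph{short} if it has boundedly many non-free steps and each of its intervals contains boundedly many cut points. It may have arbitrarily many free steps.

\begin{Lemma}\label{Short}
Given a short chain, we can refine $S$ and enlarge all the intervals of the chain by the same amounts, so that they become $S$-intervals and the chain carries them to one another in every deformation. An enlarged interval stays inside every old $S$-interval that contained the original one.
\end{Lemma}
\begin{proof}
For each interval of the chain, take the distance from its left endpoint to the nearest cut point at or to the left of that endpoint. Extend all the intervals to the left by the least of these distances, and treat the right side in the same way. The ends of the domains are cut points, so the steps are still defined, and free steps are still free.

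One of the new left endpoints is a cut point. A free step takes cut points to cut points, also after refinement. So at most one elementary refinement for each non-free step makes all the left endpoints cut points. The same applies to the right endpoints. Matched points stay matched in every deformation.
\end{proof}

The next lemma converts a strong period, whose chain may be arbitrarily long, into a certified period. Fix $\rho\succ r$ and a refinement $S$ of $S_0$, and call an item of $S$ \emph{long} if its length is $\succ\rho$. Long items, zones and free steps will refer to this $S$, although we continue to refine.

\begin{Lemma}\label{Certify}
Let $J$ be an interval with $|J|\approx\rho$ that has no point of $S_0$ in its interior and has a strong period $\tau\le|J|/1000$. Suppose that every long item has a certified period at most $|J|/20$.

Then, after refinement, two certified intervals cover all of $J$ except for a length $\prec\rho$. Each has length at least $0.99|J|$ and certified period at most $|J|/1000$. They lie inside every interval that contains $J$ and whose endpoints were already cut points.
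\end{Lemma}
\begin{proof}
Put $\theta=|J|/1000$ and write $J=[u,v]$. Choose an integer $\delta\prec\rho$ that exceeds every $w_e$ with $w_e\prec\rho$, and let $W=[u+\delta,v-\tau-\delta]$. The chain that carries $[u,v-\tau]$ to $[u+\tau,v]$ restricts to a chain
\[
W=W_0,\ W_1,\ \dots,\ W_n=W+\tau .
\]
After deleting loops, the $W_k$ are distinct. We will certify an enlargement of $W$. The reversed chain does the same for $W+\tau$, and these two intervals prove the lemma.

Each $W_k$ contains boundedly many cut points. Indeed, suppose that it contained a point of $K_e$ with $w_e<\delta$. The copy of $W_e(w_e)$ at that point would be carried back into $J$, and would give a point of $S_0$ in the interior of $J$. The other sets $K_e$ have $w_e\gtrsim\rho$, so they have boundedly many points in $W_k$. A refinement adds boundedly many points to each item.

The \emph{stations} are $W_0$, $W_n$, and the intervals at either end of a non-free step. A station other than $W_0$ and $W_n$ is \emph{deep} if it lies in a long item. All other stations are \emph{shallow}. A shallow station other than $W_0$ and $W_n$ either contains a cut point of a zone or lies in an item of a zone that has length $\lesssim\rho$. Hence all shallow stations lie within distance $\lesssim\rho$ of a bounded number of points.

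Let $W_j$ be the first shallow station that equals $W_i+\tau'$ for an earlier shallow station $W_i$, with $0<|\tau'|\le\theta$. There is one, since $W_n=W_0+\tau$. The shallow stations before $W_j$ are more than $\theta$ apart, so their number is bounded.

\textit{Case 1: no deep station precedes $W_j$.} The chain from $W_0$ to $W_j$ is short, so we may apply Lemma~\ref{Short} to it. The enlarged intervals $W_i$ and $W_j$ are then identified in every deformation, and they differ by a translation that is a form with value $\tau'$. So the enlarged $W_i$ is certified with period $|\tau'|$, and hence so is the enlarged $W_0$.

\textit{Case 2: some deep station precedes $W_j$.} Each shallow station up to $W_j$ is joined to a deep station by a short chain. By Lemma~\ref{Short}, it can be enlarged to a certified interval with period at most $|J|/20$. Form a graph whose vertices are these enlarged stations and the letters of the long items that contain deep stations before $W_j$.

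Two consecutive stations, at least one of which is shallow, are joined by a short chain. By Lemma~\ref{Short}, this gives an edge. Two consecutive deep stations are joined either by free steps or by a single step through an overlap. In the first case they have the same position in the same letter, and no edge is needed. In the second case we use the overlap as an edge, and there are boundedly many overlaps. Finally, add an edge for the intersection of the enlarged $W_i$ and $W_j$.

This graph is finite and connected, and each edge has length at least $0.98|J|$. The chain from $W_i$ to $W_j$, followed by the last edge, is a closed walk with holonomy $\pm\tau'$. By Lemma~\ref{Glue}, every vertex has a certified period dividing $\tau'$. In particular this holds for the enlarged $W_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Structure}]
Consider the nonzero values $|h(z)|$ of forms on $E_{S_0}$. Forms whose values are pairwise inequivalent under $\approx$ are linearly independent, so these values fall into finitely many $\approx$-classes. Let $\rho_1\succ\dots\succ\rho_k$ represent those that are $\succ r$, and put $\rho_{k+1}=r$. The length of any letter of any refinement is such a value. We prove the following statement by induction on $i$.
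\begin{quote}
$P(i)$: there is a refinement in which every letter of length $\succ\rho_i$ has a certified period $\lesssim\rho_i$.
\end{quote}
The statement $P(1)$ is vacuous. Suppose that $P(i)$ holds for $S$, where $i\le k$, and put $\rho=\rho_i$.

\textit{Reducing a period.} Let $Y$ be a certified subinterval of an item of $S$, with period $p\approx\rho$ and $|Y|\ge40p$. Suppose that every long item has a certified period at most $p$. By Lemma~\ref{Strong}, $Y$ contains an interval $J$ with $20p\le|J|\le40p$ and a strong period at most $|J|/1000$. Lemma~\ref{Certify} gives a subinterval of $Y$ of length at least $19p$ with certified period at most $p/25$. By Lemma~\ref{Glue}, $Y$ itself has a certified period at most $p/25$.

Apply this repeatedly to the long letter with the largest certified period. For any fixed $\eta>0$, boundedly many applications make all these periods at most $\eta\rho$.

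\textit{Certifying the items of length $\approx\rho$.} Take one item for each such letter and split it by Lemma~\ref{Strong}. Ignore any part of length $\prec\rho$. By the previous paragraph, Lemma~\ref{Certify} applies to the other parts. We obtain finitely many certified intervals, each at least $40$ times as long as its period, that cover these items except for a length $\prec\rho$. Let $S_1$ be the refinement reached so far. Every letter of $E_{S_1}$ of length $\gtrsim\rho$ lies in a long item or in one of these intervals, up to identification of items with the same letter.

\textit{Passing to the next scale.} Let $\ell\gtrsim\rho$ be a lower bound for the lengths of those letters of $E_{S_1}$ that are $\gtrsim\rho$. Continue to reduce the largest period among the long letters and the new intervals, until all these periods are at most $\ell/4$. This takes a further refinement $S_2$.

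The letters of $E_{S_1}$ of length $\gtrsim\rho$ are exactly those of length $\succ\rho_{i+1}$. Apply Lemma~\ref{Glue} to each of their classes $c$. Each of these letters receives a certified period dividing $\gcd H_c(z)$, which is $\lesssim\rho_{i+1}$ by Lemma~\ref{SmallGcd}. Every letter of $E_{S_2}$ of length $\succ\rho_{i+1}$ is a subinterval of one of them. This proves $P(i+1)$.

Now take the refinement given by $P(k+1)$. Its large letters have length $\succ r$ and certified periods $\lesssim r$. Lemma~\ref{Glue}, applied to each class, gives (2) without further refinement. Lemma~\ref{SmallGcd} gives (1).
\end{proof}

\section{Construction of Weights from Heads and Tails}\label{Exchange}

We now leave sequences and record the outcome of Section~\ref{Periods} by finite data. Note that $H_c=H_{\bar c}$, where $\bar c$ is the mirror image of $c$. Note also that the forms in $H_c$ involve no large letters outside $c$.

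\begin{Def}\label{Type}
A \emph{type} consists of the following data:
\begin{itemize}
\item a system $F$, with its letters divided into \emph{large}, \emph{medium} and \emph{tiny} letters;
\item finitely many conditions for which statement (2) of Proposition~\ref{Structure} holds;
\item a lattice $U=\bigoplus U_c$, with one summand for each pair $\{c,\bar c\}$ of classes, where $U_c$ consists of integer solutions supported on $c\cup\bar c$;
\item a constant $C$;
\item a number, called its \emph{rank}, for each group in the list $\mathcal H$ that consists of the groups in the conditions and the groups $H_c$.
\end{itemize}
We require that each $H_c$ either vanishes on $U$ or has rank at least $2$. Let $C'$ be a large constant determined by these data, to be fixed below.

A pair $(x,r)$ \emph{has this type} if at most $C$ elementary refinements of $S_0(x,r)$ give a cut set $S$, with an identification $E_S=F$, whose weight $z$ has the following properties.
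\begin{enumerate}
\item Large letters have length at least $C'r$, medium letters have length between $r/C$ and $Cr$, and tiny letters have length at most $r/C'$.
\item For each condition, $0<4\gcd H(z)\le L(z)$ and $L(z)\ge C'r$.
\item For each class, $p_c=\gcd H_c(z)$ satisfies $0<p_c\le Cr$.
\item The distance from $z$ to $\R U$ is at most $Cr$.
\item The restriction of each $H\in\mathcal H$ to $\R z+\R U$ has the recorded rank.
\end{enumerate}
\end{Def}

\begin{Prop}\label{FiniteTypes}
There is a finite set of types such that every pair $(x,r)$ with $x\in X$ has one of them.
\end{Prop}
\begin{proof}
There are countably many types, taking $C$ to be an integer. If the statement fails, choose a sequence whose $n$th pair has none of the first $n$ types, and apply Proposition~\ref{Structure} to it. Call a letter medium if its length is $\approx r$, and tiny if its length is $\prec r$. Let $U_c$ consist of the integer solutions supported on $c\cup\bar c$ that are killed by every $h\in H_c$ with $|h(z)|\lesssim r$.

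A solution that vanishes on the medium and tiny letters is a sum of solutions supported on the sets $c\cup\bar c$. Hence $\R U$ is cut out by finitely many forms whose values at $z$ are $\lesssim r$. This gives (4).

Suppose that $H_c$ does not vanish on $U$ and has rank $1$ on $\R z+\R U$. On this space each $h\in H_c$ is a fixed multiple of one form, whose value at $z$ is $\pm p_c$. So $|h(z)|\lesssim r$ for all $h\in H_c$, and then $H_c$ vanishes on $U$, a contradiction.

Thus the data form a type. Properties (1)--(3) hold for some $C$ and every fixed $C'$. So almost all the pairs have this type, contrary to their choice.
\end{proof}

For each pair $(x,r)$, choose one of these types and one cut set $S$ as in Definition~\ref{Type}. Until the end of Section~\ref{Distinct} we fix a type. The constants in $O(\cdot)$ depend on it, but not on $C'$.

Choose a basis $e_1,\dots,e_d$ of $U$ consisting of bases of the $U_c$, and a complement to $\R U$ in the space of solutions. Write $z=z^0+\sum t_je_j$, with $z^0$ in the complement. For $e_j\in U_c$, put $R_j=R_c=p_c\lceil r/p_c\rceil$. This is a multiple of $p_c$ between $r$ and $(C+1)r$.

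\begin{Def}
The \emph{head} of $(x,r)$ consists of the map $\Phi$ and the integers $\lfloor t_j/r\rfloor$. The \emph{tail} consists of $z^0$, the numbers $p_c$, and the residues $t_j\bmod R_j$.

Let $\mathrm{Hd}(T,r)$ and $\mathrm{Tl}(T,r)$ be the numbers of heads and of tails that occur among the pairs $(x,r)$ of our type with $|x|\le T$.
\end{Def}

Since $R_j\ge r$, the head, the tail and $r$ determine $x$.

\begin{Prop}\label{HeadTail}
There is a constant $A$ such that for all $r\le T$ and $r'\le T'$,
\[
\mathrm{Hd}(T,r)\,\mathrm{Tl}(T',r')\le\Lambda\,N(\Lambda Tr'/r),\qquad\text{where }\Lambda=A(\log 3TT')^{A}.
\]
\end{Prop}

We construct the required weights here and finish the proof in Section~\ref{Distinct}.

\begin{Lemma}\label{Pump}
Let $y$ and $y'$ be weights of $F$ that agree on the medium and tiny letters. Suppose that for each class $c$ there is $p_c=p_{\bar c}>0$ with the following property. Each letter of $c$ has period $p_c$ and length at least $p_c$ in both weights, and its two lengths are congruent modulo $p_c$. Then $\Orb(y)\cong\Orb(y')$.
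\end{Lemma}
\begin{proof}
Replace the units of each large letter by their positions in $\Z/p_c\Z$. This does not change the orbits. A band between two large letters now identifies two entire copies of $\Z/p_c\Z$. In a relation for a letter of $c$, all the large letters lie in $c$, so the offsets in $y$ and $y'$ agree modulo $p_c$. The other relations involve no large letters. Hence the identifications and the mirror are the same for the two weights.
\end{proof}

Let $(x,r)$ and $(x',r')$ be pairs of our type with $|x|\le T$ and $|x'|\le T'$. We mark the data of the second pair by primes, and put $\mathcal L=\bigoplus_j R_j'\Z e_j$.

\begin{Lemma}\label{Join}
There is a constant $A_0$ with the following property. Put $\lambda=\lceil A_0(\log3TT')^{A_0}\rceil$ and $\kappa=\lambda r'/r$. Then $F$ has a weight $z''$ such that
\[
z''\in z'+\mathcal L,\qquad z''=\kappa z+O(\lambda r'),\qquad \gcd H_c(z'')=p_c'\ \text{ for all }c,
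\]
and $\Orb(z'')\cong\Omega$.
\end{Lemma}
\begin{proof}
Let $m=|\mathcal H|$. Fix generators of each $H\in\mathcal H$, and regard $H(y)$ as the vector of their values. We distinguish three kinds of group:
\begin{enumerate}
\item[(a)] $H$ vanishes on $U$;
\item[(b)] $H$ does not vanish on $U$ and has rank $1$;
\item[(c)] $H$ does not vanish on $U$ and has rank at least $2$.
\end{enumerate}
The groups $H_c$ are of kind (a) or (c).

\textit{Choice of a line.} A grid $\{0,\dots,m\}^d$ is not covered by $m$ proper affine subspaces. So we can choose $0\le v_j\le m$ such that no group of kind (b) or (c) vanishes on $\sum v_jR_j'e_j$. Let $q_0\ge 2m+2$ be a constant that exceeds the absolute values of the entries of all the possible vectors $H_c(\sum v_je_j)$. Put
\[
Q=q_0!,\qquad v=Q\sum v_jR_j'e_j .
\]
By property (4), there is a point $z^*\in z'+Q\mathcal L$ with $z^*=\kappa z+O(\lambda r')$. For $H$ of kind (c), the points $y\in z'+\R U$ with $H(y)\in\R H(v)$ lie in a proper affine subspace. Using a grid again, we may assume that $H(z^*)$ and $H(v)$ are linearly independent for all such $H$. We will take $z''=y_n:=z^*+nv$ for some $0\le n\le\lambda$.

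\textit{The sieve.} For $H$ of kind (c), let $g_H$ be the greatest common divisor of the entries of $H(z^*)$ and $H(v)$. Then $g_H=O(r')$. Put $G_H(n)=\gcd H(y_n)/g_H$. This number divides a fixed nonzero $2\times2$ minor $D_H$ of the matrix $(H(z^*),H(v))$, and $\log|D_H|=O(\log 3\lambda TT')$. The entries of this matrix divided by $g_H$ are coprime. So for each prime power, the $n$ for which it divides $G_H(n)$ lie in a single residue class modulo that prime power.

For each prime $q\mid Q$ we have $q^m>m$. Hence there is a residue class of $n$ modulo $Q^m$ on which no $G_H(n)$ is divisible by any such $q^m$. Within this class, apply Lemma~\ref{Sieve} to the other primes dividing $\prod D_H$. We may also avoid the at most $m$ values of $n$ at which a group of kind (b) vanishes. If $A_0$ is large, we obtain $0\le n\le\lambda$ such that $z''=y_n$ satisfies
\begin{equation}\label{sieved}
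G_H(n)\mid Q^m\quad\text{for all $H$ of kind (c)},\qquad H(z'')\ne0\quad\text{for all $H$ of kind (b)}.
\end{equation}

\textit{The periods.} If $H_c$ is of kind (a), then $H_c(z'')=H_c(z')$. Suppose that it is of kind (c), and put $k=R_c'/p_c'$. Since $H_c$ vanishes on the other summands of $U$, we have $H_c(y_n)\equiv H_c(z')$ modulo $QR_c'$. So $\gcd H_c(z'')/p_c'$ is an integer coprime to $Qk$. On the other hand,
\[
H_c(v)/p_c'=Qk\,H_c\Big(\sum v_je_j\Big),
\]
so by the choice of $q_0$ every prime factor of $g_{H_c}/p_c'$ divides $Qk$. Hence $g_{H_c}=p_c'$, and then $G_{H_c}(n)=1$ by \eqref{sieved}. Thus $\gcd H_c(z'')=p_c'$ in both cases.

\textit{The conditions.} Take $C'$ large compared with the constants above. The medium and tiny letters have the same lengths in $z''$ as in $z'$. A large letter has length $z_a''\ge\kappa z_a/2\ge C'\lambda r'/2$. So $z''$ is a weight. For each condition $(H,L)$, we have
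\[
L(z'')\ge\tfrac34\kappa L(z)\ge\tfrac34C'\lambda r'.
\]
If $H$ is of kind (a), then $\gcd H(z'')=\gcd H(z')$, which is positive, and is $O(r')$ by property (4). If $H$ is of kind (c), then $0<\gcd H(z'')=O(r')$ by \eqref{sieved}. In both cases the condition is satisfied.

If $H$ is of kind (b), choose $h\in H$ whose restriction to $U$ generates the restrictions of all the forms in $H$. The forms in $H$ that vanish on $U$ also vanish at $z$ and at $z'$, because the rank is $1$. So $\gcd H=|h|$ at $z$ and at $z''$. Therefore
\[
0<2|h(z'')|\le2\kappa|h(z)|+O(\lambda r')\le\tfrac12\kappa L(z)+O(\lambda r')\le L(z'').
\]

Thus $z'$ and $z''$ both satisfy all the conditions. In both weights each letter of $c$ has period $p_c'$. By Lemma~\ref{Pump}, $\Orb(z'')\cong\Orb(z')\cong\Omega$.
\end{proof}

By Lemma~\ref{Deform}, the weight $x''=\Phi z''$ lies in $X$. Here $\Phi$ is the map belonging to $(x,r)$.

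\section{Distinctness of Weights from Heads and Tails}\label{Distinct}

We keep the notation of Lemma~\ref{Join}. To recover the head and the tail from $x''$, we first compare $I(x)$ with its deformation $I(x'')$.

\begin{Lemma}\label{Distortion}
Let an $S$-interval have length $\ell$ in $I(x)$ and length $\ell''$ in $I(x'')$. Then $\ell''=O(\kappa(\ell+r))$. If $\ell\ge r/1000$, then $\kappa\ell/\lambda=O(\ell'')$.
\end{Lemma}
\begin{proof}
The interval has $O(1+\ell/r)$ items, and $z_a''=\kappa z_a+O(\kappa r)$ for every letter. This gives the first bound. If $\ell\ge r/1000$ and $C'$ is large, then the tiny items contribute at most $\ell/2$ to $\ell$. A medium letter has $z_a''=z_a'\ge r'/C\ge z_ar'/(C^2r)$, and a large letter has $z_a''\ge\kappa z_a/2$. Since $r'/r=\kappa/\lambda$, the second bound follows.
\end{proof}

This is the last requirement on $C'$.

\begin{Lemma}\label{Recover}
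Given $r,r',T,T'$ and $x''$, there are at most $O(\lambda^{O(1)})$ possibilities for the head of $(x,r)$ and the tail of $(x',r')$.
\end{Lemma}
\begin{proof}
We first recover the set $K_e''\subset I(x'')$ corresponding to $K_e$, for each side $e$. By Lemma~\ref{Distortion}, there is a power of two $w$, comparable to $\kappa w_e$, with two properties. Every closed gate of $K_e''$ lies within $w$ of an end of a domain. Distinct points of $K_e''$ in the same interval are at least a constant times $w/\lambda$ apart. Since $w_e\le T+1$, there are $O(\log3\lambda TT')$ possibilities for $w$.

Fix $w$, and rebuild $K_e''$ from its singular point by examining the gates of the points found so far in a fixed order. A gate farther than $w$ from both ends of its domain is open. For any other gate, we must be told whether it is closed. There are $O(\lambda)$ such gates, and only $O(1)$ of them are closed. So there are $O(\lambda^{O(1)})$ possible sequences of answers, and each determines $K_e''$.

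This recovers the cut set corresponding to $S_0$. By Lemma~\ref{Deform}, it has the same unmatched points as $S_0$. There are boundedly many choices for the elementary refinements and for the identification with $F$. These choices determine $\Phi$ and $z''$.

Since $z''\in z'+\mathcal L$ and $\gcd H_c(z'')=p_c'$, the weight $z''$ determines the tail of $(x',r')$. Since $z''=\kappa z+O(\lambda r')$, it determines each $t_j/r$ up to $O(1)$. This leaves boundedly many heads.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{HeadTail}]
For each head and each tail being counted, choose pairs that realize them and form $x''\in X$. By Lemma~\ref{Distortion}, $|x''|=O(\kappa T)=O(\lambda Tr'/r)$. By Lemma~\ref{Recover}, each $x''$ is obtained $O(\lambda^{O(1)})$ times.
\end{proof}

\section{Surface Counts in Atoroidal 3-Manifolds}\label{Counts}

Let $N_t(T,r)$ be the number of $x\in X$ with $|x|\le T$ for which $(x,r)$ was assigned the type $t$. It is at most $\mathrm{Hd}(T,r)\,\mathrm{Tl}(T,r)$. Applying Proposition~\ref{HeadTail} twice gives
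\begin{equation}\label{key}
N_t(T,r)\,N_t(T',r')\le\Lambda^2\,N(\Lambda Tr'/r)\,N(\Lambda T'r/r')
\end{equation}
whenever $r\le T$ and $r'\le T'$.

\begin{proof}[Proof of Theorem~\ref{orbits}]
Put $f(n)=\log_2\max\{1,N(2^n)\}$. This function is nondecreasing, and $f(n)=O(n+1)$ because the weights are lattice points.

\textit{Existence of the exponent.} For each type $t$ that occurs, fix $T'$ and $r'\le T'$ with $N_t(T',r')\ge1$. Apply \eqref{key} with $T=2^{u+v}$ and $r=2^v$, and sum over the finitely many types. For a constant $A_1$ and all positive integers $u,v$, writing $n=u+v$, we get
\begin{equation}\label{rough}
f(n)\le f(u+A_1\log n)+f(v+A_1\log n)+A_1\log n .
\end{equation}
To remove the shifts, we claim that for all $w,h\ge0$,
\begin{equation}\label{shift}
f(w+h)\le f(w)+O\big(h+\log(w+h+2)\big).
\end{equation}
Take $n=\lceil w+h\rceil+1$ and $u=\lfloor w-A_1\log n\rfloor$. If $u\ge1$, apply \eqref{rough} with $v=n-u$, and use the linear bound on $f$ for the term involving $v$. If $u<1$, the linear bound alone gives \eqref{shift}.

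From \eqref{rough} and \eqref{shift},
\[
f(u+v)\le f(u)+f(v)+O(\log(u+v)).
\]
By Theorem~\ref{dBE}, $f(n)/n$ converges to some $s\ge0$.

\textit{The lower bound.} Iterating $f(2n)\le2f(n)+O(\log 2n)$ gives $f(2^kn)/2^k\le f(n)+O(\log 2n)$, uniformly in $k$. Letting $k\to\infty$, we obtain $f(n)\ge sn-O(\log 2n)$.

\textit{The upper bound.} Let $m$ be the number of types and let $n$ be a large integer. Consider the $m+1$ scales $r_j=2^{j\lfloor n/2m\rfloor}$, for $0\le j\le m$. At each of them some type $t$ has $N_t(2^n,r_j)\ge N(2^n)/m$, and two of the scales share a type. Apply \eqref{key} to these two scales with $T=T'=2^n$, and use \eqref{shift}. For an integer $d$ with $n/3m\le d\le n/2$, we get
\[
2f(n)\le f(n+d)+f(n-d)+O(\log n).
\]
For such $d$, the function $\psi(n)=(\log n)^2$ satisfies $\psi(n+d)+\psi(n-d)-2\psi(n)\le-c\log n$ for a constant $c>0$. So there are $K$ and $n_0$ such that, for every $\varepsilon>0$, the function
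\[
G(n)=f(n)-(s+\varepsilon)n-K\psi(n)
\]
satisfies $2G(n)<G(n+d)+G(n-d)$ for all $n\ge n_0$.

Since $G(n)\to-\infty$, it has a maximum on the positive integers. The last inequality shows that the maximum is attained below $n_0$, so $G\le f(n_0)$. Letting $\varepsilon\to0$ gives $f(n)\le sn+O((\log n)^2)$. Since $N$ is nondecreasing, the two bounds on $f$ prove the theorem.
\end{proof}

We now prove Theorem~\ref{main}.

\begin{proof}[Proof of Theorem~\ref{main}]
Among the branched surfaces of Theorem~\ref{Oertel}, keep those that carry a closed, connected, orientable surface with positive weights. They are closed, and there is at least one. For each of them, take the system of Lemma~\ref{BranchedSystem}, with $\Omega$ two points interchanged by the involution. Let $N_i$ be its counting function. Since $M$ is orientable, the weights counted by $N_i$ are the connected orientable surfaces carried by $B_i$ with positive weights.

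The double of any nonzero surface carried by $B_i$ is orientable, and hence essential. Since $M$ is atoroidal, it has negative Euler characteristic. The cone of nonnegative weights on $B_i$ is rational and $\chi$ is linear on it. So $-\chi$ is bounded above and below by positive multiples of $|x|$. By Theorem~\ref{Oertel}, there is therefore a constant $C$ such that
\[
\max_iN_i(g/C)\le\bar a_M(g)\le\sum_iN_i(Cg).
\]
Apply Theorem~\ref{orbits} to each $N_i$, and let $s$ be the largest of the exponents.
\end{proof}

\textit{Remark}. Taking $\Omega$ to be $k$ interchanged pairs of points, the same proof applies to closed orientable essential surfaces with exactly $k$ components, counted by $-\chi$. For each $k$, this count is identically zero or obeys the bounds of Theorem~\ref{main} with its own exponent.

\end{document}
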